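\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\del}{\partial}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\im}{Im}

\title{\scshape A Faber--Krahn theorem for the magnetic Laplacian in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the planar magnetic Faber--Krahn theorem of Erd\H{o}s to all
dimensions. In $\R^{2n}$, among all domains of given volume and all magnetic
fields with a given positive lower bound on their trace, the principal Dirichlet
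eigenvalue is minimized only by a ball with a constant isotropic field. In odd
dimensions, and in particular for a constant field in $\R^3$, optimal domains
exist, and each of them is a solid of revolution with a mirror symmetry. We first
prove a rearrangement inequality in which the domain is replaced by a phase-field,
and then pass to the sharp interface limit. The diffuse inequality also shows that
all minimizers of Pekar's polaron functional in a constant magnetic field are
axially symmetric, for every field strength.
\end{abstract}

\section{Introduction}

By the \emph{Faber--Krahn theorem}, a ball has the lowest principal Dirichlet
eigenvalue among all domains of the same volume. For a charged particle in a
magnetic field with vector potential $A$, the corresponding eigenvalue problem is
\begin{equation}\label{EVP}
 (-i\nabla-A)^2u=\lambda u\quad\text{in }\Omega\subset\R^d,
 \qquad u=0\quad\text{on }\del\Omega .
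\end{equation}
The classical proof does not apply, because the eigenfunctions are complex and
passing to their modulus discards the field. In 1996, Erd\H{o}s \cite{Erdos} proved
that for a constant field in the plane the disk is nevertheless optimal. To our
knowledge, no sharp counterpart has been known in any dimension $d\ge3$. For $d=3$,
Baur \cite{Baur} showed that optimal domains have to elongate along a strong field,
and he computed candidates which are rotationally symmetric. We know of no previous
proof that optimal domains exist or that they have this symmetry.

In this paper, we prove a sharp inequality for \eqref{EVP} in every dimension and
analyze its equality case (Theorem~\ref{THM:FK}). The field need not be constant.
In even dimensions, the optimal domain is the ball (Corollary~\ref{COR:EVEN}). In
odd dimensions, optimal domains exist and all of them are solids of revolution
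(Theorem~\ref{THM:ODD}). This settles the existence and symmetry problem for a
constant field in $\R^3$.

Our starting point is the approach of H\"uttl, Knopf and Laux \cite{HKL} to the
non-magnetic theorem. They encode the domain in a potential that depends on a
phase-field, rearrange the phase-field together with the eigenfunction, and take
the sharp interface limit afterwards. They treat equality by the theorem of Brothers
and Ziemer \cite{BZ}, as we do. In the magnetic problem, the diffuse level has a
specific use. Rearranging $|u|$ in the directions transversal to the field
controls only a \emph{relaxed} energy, in which the profile may flatten at no cost
(Lemma~\ref{LEM:PS}). One has to show that the relaxation does not lower the
eigenvalue. For a bounded symmetric potential, this follows from a cone of functions
that is invariant under the associated semigroup (Theorem~\ref{THM:DIFF}). The
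limit then transfers the statement to arbitrary domains, without any boundary
regularity.

The diffuse inequality is also useful in itself. Like the cost functional of
\cite{HKL}, Pekar's polaron energy is the minimum of an eigenvalue plus a gradient
energy of the potential. Without a magnetic field, its minimizer is radial by a
theorem of Lieb \cite{Lieb}. With a constant field, minimizers exist by work of
Griesemer, Hantsch and Wellig \cite{GHW}. We show that they are real and axially
symmetric for every field strength (Theorem~\ref{THM:POL}).

Several ingredients come from earlier work. The idea of measuring the magnetic flux
through the superlevel sets of $|u|$ is due to Erd\H{o}s \cite{Erdos}, and for
$d=2$ Lemma~\ref{LEM:PS} is close to his argument. A related level set computation
for holomorphic functions underlies the Faber--Krahn inequality of Nicola and Tilli
\cite{NT}. The way we complete squares is a weighted form of Bogomol'nyi's
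decomposition \cite{Bog}, and the sign condition $\kappa\ge0$ below resembles an
inequality of Gustafson and Sigal \cite{GS} for type I vortices. That ground states
in monotone axial potentials have zero angular momentum goes back to Avron, Herbst
and Simon \cite{AHS}. For a stability version of the planar theorem, see
\cite{GJM}, and for the symmetry of nonlinear ground states in weak fields,
see \cite{BNV}.

Section~\ref{SEC:PRE} collects notation and tools, Section~\ref{SEC:MAIN} states
the results, and Section~\ref{SEC:PROOF} contains the proofs.

\section{Preliminaries and important tools}\label{SEC:PRE}

\subsection{Notation}
Let $d\ge2$ and $n=\lfloor d/2\rfloor$. We write $x=(z,y)$ with $z\in\R^{2n}$ and
$y\in\R$ if $d$ is odd. If $d$ is even, $y$ and all terms containing it are to be
omitted. Vector fields are split accordingly as $X=(X^z,X^y)$. We set $r=|z|$,
$\del_r=\frac zr\cdot\nabla_z$ and
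$Jz=(-z_2,z_1,\dots,-z_{2n},z_{2n-1})$. A function of $(r,y)$ alone is called
\emph{axial}. A \emph{domain} is a nonempty connected open set, $\|\cdot\|$ is the
$L^2$-norm, and $s_+=\max\{s,0\}$.

\subsection{Assumptions}
The magnetic field of $A$ is the antisymmetric matrix
$\mathrm dA=(\del_jA_l-\del_lA_j)_{j,l}$. Its \emph{trace} with respect to $J$ is
\[
 \beta_A=\sum_{j=1}^n(\del_{2j-1}A_{2j}-\del_{2j}A_{2j-1})=-\Div_z(JA^z).
\]
We fix $b>0$ and make the following assumptions throughout.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} The vector potential satisfies $A\in C^\infty(\R^d;\R^d)$ and
$\beta_A\ge nb$.
\item A \emph{phase-field} is a bounded measurable function
$\varphi:\R^d\to[0,\infty)$ such that $|\{\varphi>t\}|<\infty$ for all $t>0$.
\end{enumerate}
The model potential is $A_b(z,y)=\frac b2(Jz,0)$, for which $\beta_{A_b}=nb$.

\begin{Rem}\label{REM:CONST}
In suitable orthonormal coordinates, a constant field consists of $n$ planar blocks
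of strengths $b_1,\dots,b_n\ge0$. Hence every nonzero constant field satisfies
\ref{A1} with $nb=b_1+\dots+b_n$, which is its lowest Landau level. For $d=3$,
$\beta_A$ is the third component of $\operatorname{curl}A$, and every constant field
of strength $b$ is a rotation of $\mathrm dA_b$.
\end{Rem}

\subsection{Symmetric-decreasing rearrangements}
Let $g^*$ denote the symmetric-decreasing rearrangement of a function
$g:\R^N\to[0,\infty)$ whose sets $\{g>t\}$, $t>0$, have finite measure. We use the
following known facts. For (a), (b) and (d), see \cite[Chapter~3]{LL}. Part (c) is
due to P\'olya--Szeg\H{o} and Brothers--Ziemer \cite{BZ}; for functions without
compact support, see \cite[Theorem~1 and Section~2]{BF}.

\begin{Lem}\label{LEM:SDR}
Let $g,h$ be as above.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item The rearrangement preserves order and the measure of superlevel sets, and
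$\|g^*-h^*\|\le\|g-h\|$. If $\Phi$ is continuous and non-decreasing with
$\Phi(0)=0$, then $\Phi(g)^*=\Phi(g^*)$.
\item We have $\int gh\le\int g^*h^*$. If $g$ is radial and strictly decreasing, and
both sides are finite and equal, then $h=h^*$.
\item If $g\in H^1(\R^N)$, then $g^*\in H^1(\R^N)$ and
$\|\nabla g^*\|\le\|\nabla g\|$. In case of equality, the superlevel sets of $g$ are
balls up to null sets. If, in addition, $\nabla g^*\ne0$ a.e.\ in
$\{0<g^*<\operatorname{ess\,sup}g\}$, then $g$ is a translate of $g^*$.
\item If $k>0$ is radial and strictly decreasing, then
$\int g\,(k*h)\le\int g^*(k*h^*)$. If both sides are finite, positive and equal, then
$g$ and $h$ are translates of $g^*$ and $h^*$ by the same vector.
\end{enumerate}
\end{Lem}

\begin{Def}
For a function $g\ge0$ on $\R^d$, we let $g^*(\cdot,y)$ be the rearrangement of
$g(\cdot,y)$ in $\R^{2n}$. For a domain $\Omega$ of finite measure, we set
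$\Omega^*=\{|z|<R_\Omega(y)\}$, where the ball of radius $R_\Omega(y)\in[0,\infty]$
in $\R^{2n}$ has the same measure as the slice $\Omega_y$.
\end{Def}

The function $R_\Omega$ is lower semicontinuous, so $\Omega^*$ is a domain with
$|\Omega^*|=|\Omega|$. If $d$ is even, it is a ball. Applying
Lemma~\ref{LEM:SDR}(a) to difference quotients and (c) to slices, we see that
$g\mapsto g^*$ increases neither $\|\nabla_zg\|$ nor $\|\del_yg\|$. The same holds
for \emph{Steiner symmetrization}, that is, rearrangement in the variable $y$.

\subsection{Magnetic Sobolev functions}
Let $\nabla_A=\nabla-iA$, $\E_A(u)=\int|\nabla_Au|^2$ and
$H^1_A=\{u\in L^2(\R^d;\mathbb C):\E_A(u)<\infty\}$. The space $C_c^\infty$ is dense
in $H^1_A$, and $\rho=|u|\in H^1(\R^d)$ for $u\in H^1_A$
\cite[Theorems~7.21 and~7.22]{LL}. On $\{u\ne0\}$ we have
\begin{equation}\label{POLAR}
 \nabla_Au=\frac u\rho\,(\nabla\rho+i\eta),\qquad
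 \eta=\rho\,\xi,\qquad \xi=\im\frac{\nabla_Au}{u}.
\end{equation}
On $\{u=0\}$, both $\nabla_Au$ and $\nabla\rho$ vanish a.e., and we set $\eta=0$.
Where $u$ is smooth and nonzero, $\xi+A$ is locally the gradient of the phase, so
that $\mathrm d\xi=-\mathrm dA$.

\section{Formulation of the problem and the main results}\label{SEC:MAIN}

For a domain $\Omega$ of finite measure and a phase-field $\varphi$, we define
\[
 \lambda(A,\Omega)=\inf_{u\in C_c^\infty(\Omega),\,\|u\|=1}\E_A(u),\qquad
 \lambda(A,\varphi)=\inf_{u\in H^1_A,\,\|u\|=1}\Big(\E_A(u)-\int\varphi|u|^2\Big).
\]
The first number is the principal eigenvalue of \eqref{EVP}. Since
$|\Omega|<\infty$, it is attained in the closure of $C_c^\infty(\Omega)$ in $H^1_A$,
and every minimizer is smooth in $\Omega$. The second number is its diffuse version:
$\lambda(A,M\mathbf 1_\Omega)+M$ corresponds to a wall of height $M$ outside
$\Omega$.

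For a real function $f$, we write
\[
 p=-\del_rf,\qquad q=\tfrac12brf,
\]
and we introduce the oscillator energy and its relaxation,
\[
 \E(f)=\int|\nabla f|^2+q^2,\qquad
 Q(f)=\int nb\,f^2+(p-q)_+^2+|\del_yf|^2 .
\]
If $f$ is axial and $\E(f)<\infty$, then $2\int pq=nb\int f^2$, and therefore
\begin{equation}\label{EQ:RELAX}
 \E_{A_b}(f)=\E(f)=Q(f)+\int(q-p)_+^2 .
\end{equation}
It is $Q$, rather than $\E$, that is controlled under rearrangement.

\begin{Lem}[Relaxed magnetic P\'olya--Szeg\H{o} inequality]\label{LEM:PS}
Every $u\in H^1_A$ satisfies $Q(|u|^*)\le\E_A(u)$.
\end{Lem}

In the presence of a symmetric potential, nothing is lost by the relaxation.

\begin{Thm}[Phase-field inequality]\label{THM:DIFF}
Let $\psi=\psi^*$ be a phase-field. Then
\begin{equation}\label{EST:DUAL}
 \E_A(u)-\int\psi\,(|u|^*)^2\ge\lambda(A_b,\psi)\,\|u\|^2
 \qquad\text{for all }u\in H^1_A .
\end{equation}
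In particular, $\lambda(A,\varphi)\ge\lambda(A_b,\varphi^*)$ for every phase-field
$\varphi$.
\end{Thm}

The sharp interface limit gives our main result.

\begin{Thm}[Magnetic Faber--Krahn inequality]\label{THM:FK}
For every domain $\Omega\subset\R^d$ of finite measure,
\[
 \lambda(A,\Omega)\ge\lambda(A_b,\Omega^*).
\]
If equality holds, then $\mathrm dA=\mathrm dA_b$ in $\Omega$, and there is
$c\in\R^{2n}$ such that $\Omega=\Omega^*+(c,0)$ up to a null set.
\end{Thm}

For $m>0$, we now consider the optimization problem
\begin{equation}\label{OP}
 \text{minimize }\lambda(A,\Omega)\text{ over all $A$ with \ref{A1} and all domains
 with }|\Omega|=m. \tag{OP}
\end{equation}
By Theorem~\ref{THM:FK}, the infimum does not change if $A=A_b$ is prescribed. For
$d=3$, this is the problem of minimizing the eigenvalue in a given constant field.
In even dimensions, Theorem~\ref{THM:FK} solves \eqref{OP} immediately.

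\begin{Cor}[Even dimensions]\label{COR:EVEN}
Let $d=2n$. Then $A_b$ and the ball of volume $m$ solve \eqref{OP}. For every
solution, $\Omega$ is a ball up to a null set and $\mathrm dA=\mathrm dA_b$ in
$\Omega$.
\end{Cor}

\begin{Thm}[Odd dimensions]\label{THM:ODD}
Let $d=2n+1$. Then \eqref{OP} has a solution. For every solution,
$\mathrm dA=\mathrm dA_b$ in $\Omega$, and up to a translation and a null set,
\[
 \Omega=\{(z,y):|z|<R(|y|)\}\qquad\text{with a non-increasing function }R .
\]
\end{Thm}

Finally, let $d=3$ and $\alpha>0$. The magnetic Pekar functional is
\[
 P(u)=\E_{A_b}(u)-\alpha D(|u|^2),\qquad
 D(g)=\iint\frac{g(x)g(x')}{|x-x'|}\dd x\dd x' .
\]
It is invariant under the magnetic translations
$u\mapsto e^{iA_b(a)\cdot x}u(x-a)$, $a\in\R^3$, and it attains its minimum under
the constraint $\|u\|=1$ \cite{GHW}.

\begin{Thm}[Symmetry of the magnetic polaron]\label{THM:POL}
Let $b,\alpha>0$. Up to a magnetic translation and a constant phase, every minimizer
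of $P$ with $\|u\|=1$ is a positive function of $|z|$ and $|y|$ which is
non-increasing in both variables.
\end{Thm}

\begin{Rem}
We do not determine the profile $R$ in Theorem~\ref{THM:ODD}, and we do not claim
uniqueness there or in Theorem~\ref{THM:POL}. For a \emph{prescribed} constant field
in dimension $d\ge4$ whose strengths $b_j$ are not all equal, the inequality of
Theorem~\ref{THM:FK} holds but is strict. We do not identify the best domain for
such a field.
\end{Rem}

\section{Proofs}\label{SEC:PROOF}

\begin{proof}[Proof of Lemma~\ref{LEM:PS}]
Let $\rho=|u|$ and $f=\rho^*\in H^1(\R^d)$. By \eqref{POLAR},
\begin{equation}\label{EST:Y}
 \int|(\del_y-iA^y)u|^2=\int|\del_y\rho|^2+|\eta^y|^2\ge\int|\del_yf|^2 .
\end{equation}
For a.e.\ $y$, the slice $u(\cdot,y)$ lies in the magnetic Sobolev space on
$\R^{2n}$ with potential $A^z(\cdot,y)$. It therefore suffices to treat one slice,
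and we assume $d=2n$ from now on.

\emph{Step 1: The flux through the level sets.}
For a Borel function $\theta:[0,\infty)\to[0,1]$, let
$\Theta(t)=\int_0^ts\,\theta(s)\dd s$. We claim that
\begin{equation}\label{EST:FLUX}
 \int\theta(\rho)\,\eta\cdot J\nabla\rho\ \ge\ nb\int\Theta(\rho)
 \ =\ \int\theta(f)\,pq .
\end{equation}
For the equality, we use the layer cake formula on one side, and the substitution
$t=f(r)$ with $r\,|\del B_r|=2n|B_r|$ on the other. Both sides become
$nb\int_0^\infty t\,\theta(t)\,|\{f>t\}|\dd t$.

For the inequality, first let $u\in C_c^\infty$ and $\theta\in C_c^\infty(0,\infty)$.
Then $\Theta(\rho)$ is smooth and compactly supported in $\{u\ne0\}$, where
$\Div(J\xi)=\beta_A$. Hence
\[
 \int\theta(\rho)\,\eta\cdot J\nabla\rho=\int\xi\cdot J\nabla\Theta(\rho)
 =\int\beta_A\,\Theta(\rho)\ge nb\int\Theta(\rho).
\]
By \eqref{POLAR}, we have
$\eta\cdot J\nabla\rho=-\frac12\im(\overline{\nabla_Au}\cdot J\nabla_Au)$, and
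$|\Theta(s)-\Theta(t)|\le\frac12|s^2-t^2|$. So the inequality extends to
$u\in H^1_A$ by density. For fixed $u$, it compares the integrals of $\theta$
against two finite signed measures on $(0,\infty)$. It therefore extends to all
Borel functions $\theta$ with values in $[0,1]$.

\emph{Step 2: The choice of the weight.}
Let $r(t)$ be the radius of the ball $\{f>t\}$. If $r(t)>0$ and $p$ exists and is
positive at this radius, let $\theta(t)$ be the value of $\min\{1,q/p\}$ there.
Otherwise let $\theta(t)=1$. Since $r(f(s))=s$ at every radius $s$ with $p(s)>0$, we
obtain $\theta(f)\,p=\min\{p,q\}$ a.e.

Let $G(t)=\int_0^t\sqrt{1-\theta(s)^2}\dd s$. Completing the square gives
\begin{equation}\label{EQ:SQUARE}
 \E_A(u)=\|\eta-\theta(\rho)J\nabla\rho\|^2+\|\nabla G(\rho)\|^2
 +2\int\theta(\rho)\,\eta\cdot J\nabla\rho .
\end{equation}
We drop the first term, apply Lemma~\ref{LEM:SDR}(c) to the second, and apply
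\eqref{EST:FLUX} to the third. This yields
\[
 \E_A(u)\ge\int p^2-\min\{p,q\}^2+2q\min\{p,q\}=\int2pq+(p-q)_+^2 .
\]
The identity in \eqref{EST:FLUX} with $\theta\equiv1$ reads $\int2pq=nb\int f^2$, so
the right-hand side is $Q(f)$.
\end{proof}

To bound $Q$ from below, we use a one-sided form of Picone's inequality.

\begin{Lem}\label{LEM:PIC}
Let $O\subset\R^d$ be open and invariant under rotations in $z$, and let
$V\in L^\infty(O)$. Suppose that $W\in C^1(O)$ is positive and axial, and that
$-\Delta W+(\frac14b^2r^2-V)W\ge0$ weakly in $O$. Set
\[
 \kappa=-\frac{\del_rW}{W}-\frac{br}2,\qquad \tau=\frac{\del_yW}{W}.
\]
Then every $f\in H^1(\R^d)$ with $f\ge0$ and compact support in $O$ satisfies
\begin{equation}\label{EST:PIC}
 Q(f)-\int Vf^2\ge
 \int_O(p-q)_+^2-2\kappa f(p-q)+\kappa^2f^2+(\del_yf-\tau f)^2 .
\end{equation}
If $\kappa\ge0$, the integrand is non-negative. Where $\kappa f>0$, it vanishes only
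if $p-q=\kappa f$ and $\del_yf=\tau f$.
\end{Lem}

\begin{proof}
By approximation, we may assume that $f$ is Lipschitz. We test the differential
inequality with $f^2/W$. A direct computation gives
\[
 \nabla W\cdot\nabla\frac{f^2}W+q^2
 =2pq+2\kappa f(p-q)-\kappa^2f^2+2\tau f\,\del_yf-\tau^2f^2 .
\]
The integral of this expression is at least $\int Vf^2$. Since
$\int2pq=nb\int f^2$, we obtain \eqref{EST:PIC}. The last two claims follow from
\[
 s_+^2-2as+a^2=(s_+-a)^2+2a(-s)_+
\]
with $s=p-q$ and $a=\kappa f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:DIFF}]
Let $H_0=-\Delta+\frac14b^2r^2$, and let $\Lambda(\psi)$ be the bottom of the
spectrum of $H=H_0-\psi$ in $L^2(\R^d;\R)$. With $\gamma=e^{-br^2/4}$, consider the
closed convex cone
\[
 \mathcal C=\{\gamma w\in L^2(\R^d):\ w\ge0\text{ is axial and non-increasing in }r\}.
\]
We have $\gamma^{-1}H_0\gamma=-\Delta+bz\cdot\nabla_z+nb$. Mehler's formula thus gives
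\[
 e^{-tH_0}(\gamma w)(z,y)=e^{-nbt}\,\gamma(z)\,(K_t*w)(e^{-bt}z,y),
\]
where $K_t$ is the centered Gaussian density with variance $(1-e^{-2bt})/b$ in each
$z$-direction and $2t$ in the $y$-direction. The convolution of two
symmetric-decreasing functions on $\R^{2n}$ is symmetric-decreasing. Hence
$e^{-tH_0}$ preserves $\mathcal C$. So does multiplication by $e^{t\psi}$, because
$\psi=\psi^*$. By Trotter's product formula, $e^{-tH}$ preserves $\mathcal C$.

For $\mu<\Lambda(\psi)$ and $g=\gamma e^{-y^2}\in\mathcal C$, it follows that
\[
 W=(H-\mu)^{-1}g=\int_0^\infty e^{\mu t}e^{-tH}g\dd t\in\mathcal C .
\]
By elliptic regularity and the strong maximum principle, $W$ is $C^1$ and positive.
The fact that $W/\gamma$ is non-increasing in $r$ means precisely that $\kappa\ge0$.
We apply Lemma~\ref{LEM:PIC} with $O=\R^d$ and $V=\psi+\mu$, and let
$\mu\nearrow\Lambda(\psi)$. This proves
\begin{equation}\label{EST:QPSI}
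 Q(f)-\int\psi f^2\ge\Lambda(\psi)\|f\|^2
 \qquad\text{for all compactly supported }f\in H^1(\R^d),\ f\ge0 .
\end{equation}
Together with Lemma~\ref{LEM:PS}, this gives \eqref{EST:DUAL} with the constant
$\Lambda(\psi)$ for $u\in C_c^\infty$. The case $u\in H^1_A$ follows by density and
Lemma~\ref{LEM:SDR}(a). By Lemma~\ref{LEM:SDR}(b), we conclude that
$\lambda(A,\varphi)\ge\Lambda(\varphi^*)$ for every phase-field $\varphi$.

It remains to see that $\Lambda(\psi)=\lambda(A_b,\psi)$. We have just shown
``$\le$''. Conversely, replacing a real function by its quadratic mean over the
spheres $\{|z|=r\}$ does not increase $\E$. Hence $\Lambda(\psi)$ is an infimum over
axial functions, on which $\E=\E_{A_b}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:FK}]
Let $\Lambda$ be the principal Dirichlet eigenvalue of $H_0$ in $\Omega^*$. It is
simple, and its normalized positive eigenfunction $W$ is axial and real analytic in
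$\Omega^*$. We extend $W$ by zero.

\emph{Step 1: The sharp interface limit.} We claim that
\begin{equation}\label{EST:QOM}
 Q(f)\ge\Lambda\|f\|^2\qquad\text{for all $f\in H^1(\R^d)$, $f\ge0$, with compact
 support in }\Omega^* .
\end{equation}
Let $\|f\|=1$, and let $K$ consist of all points $(z',y)$ with $|z'|\le|z|$ for some
$(z,y)\in\operatorname{supp}f$. This is a compact subset of $\Omega^*$. By
\eqref{EST:QPSI} with $\psi=M\mathbf 1_K$,
\[
 Q(f)\ge\Lambda(M\mathbf 1_K)+M
 =\inf_{\|v\|=1}\Big(\E(v)+M\int_{\R^d\setminus K}v^2\Big).
\]
As $M\to\infty$, almost minimizers are bounded in $H^1$ and their mass outside $K$
tends to zero. A subsequence converges in $L^2$ to some $v$ with $\|v\|=1$,
$\E(v)\le Q(f)$ and $v=0$ outside $K$. Thus $v\in H^1_0(\Omega^*)$, and
\eqref{EST:QOM} follows.

Now let $u\in C_c^\infty(\Omega)$. The measure of the slices of
$\operatorname{supp}u$ is upper semicontinuous in $y$, and it is less than
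$|\Omega_y|$ whenever the slice is nonempty. Hence $|u|^*$ has compact support in
$\Omega^*$. Lemma~\ref{LEM:PS} and \eqref{EST:QOM} give
$\lambda(A,\Omega)\ge\Lambda$. In particular, $\lambda(A_b,\Omega^*)\ge\Lambda$, and
testing with $W$ shows that $\lambda(A_b,\Omega^*)=\Lambda$. This proves the
inequality.

\emph{Step 2: The function $\kappa$ associated with $W$ is positive a.e.\ in
$\Omega^*$.}
By density, \eqref{EST:QOM} also holds for $W$. Since $\E(W)=\Lambda$,
\eqref{EQ:RELAX} shows that $p\ge q$ for $W$, that is, $\kappa\ge0$. The function
$\kappa$ is real analytic on the connected set $\Omega^*\setminus\{z=0\}$. If it
vanished identically, $W$ would be a positive multiple of $\gamma$ on each nonempty
slice of $\Omega^*$. This is impossible, because almost every slice is bounded and
$W(\cdot,y)\in H^1(\R^{2n})$ for a.e.\ $y$. Hence $\kappa>0$ a.e.

\emph{Step 3: In case of equality, $|u|^*=W$.}
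Let $\lambda(A,\Omega)=\Lambda$. Let $u$ be a normalized eigenfunction, extended by
zero, and set $\rho=|u|$ and $f=\rho^*$. Choose $u_j\in C_c^\infty(\Omega)$ with
$u_j\to u$ in $H^1_A$. Then $f_j=|u_j|^*$ converges to $f$ strongly in $L^2$ and
weakly in $H^1$.

We apply Lemma~\ref{LEM:PIC} to $f_j$, with $O=\Omega^*$ and $V=\Lambda$. By
Lemma~\ref{LEM:PS}, the right-hand side of \eqref{EST:PIC} is at most
$\E_A(u_j)-\Lambda\|u_j\|^2$, which tends to zero. Its integrand is non-negative and
convex in the gradient, with locally bounded coefficients. By weak lower
semicontinuity on compact subsets of $\Omega^*$, it vanishes a.e.\ for $f$.
Therefore $\nabla(f/W)=0$ a.e.\ in $\{f>0\}$. The same is true a.e.\ in
$\Omega^*\cap\{f=0\}$. As $\Omega^*$ is connected and $f$ vanishes outside of it, we
obtain $f=W$.

\emph{Step 4: The shape and the field.}
We now have $Q(f)=\Lambda=\E_A(u)$. So equality holds in \eqref{EST:Y}, and it holds
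in the estimate of \eqref{EQ:SQUARE} on almost every slice. This means that
\begin{equation}\label{EQ:RIGID}
 \eta^y=0,\qquad\|\del_y\rho\|=\|\del_yW\|,\qquad
 \eta^z=\theta(\rho)J\nabla_z\rho,
\end{equation}
and that $G(\rho)$ gives equality in Lemma~\ref{LEM:SDR}(c) on almost every slice.
Here $\theta$ and $G$ depend on the slice.

On almost every nonempty slice, Step 2 gives $p>q$, and so $\theta(f)=q/p<1$, a.e.\
in $\{f>0\}$. Since the profile of $f$ is locally absolutely continuous, $\theta<1$
a.e.\ in the range of $f$. Thus $G$ is strictly increasing on this range, and
$\nabla_zG(f)\ne0$ a.e.\ in $\{f>0\}$. Lemma~\ref{LEM:SDR}(c) and \eqref{EQ:RIGID}
provide $c(y)\in\R^{2n}$ such that, almost everywhere,
\begin{equation}\label{EQ:SHIFT}
 \rho(z,y)=W(z-c(y),y),\qquad
 \xi=-\tfrac b2\big(J(z-c(y)),0\big)\ \text{ on }U:=\{x\in\Omega:u(x)\neq0\}.
\end{equation}
Note that $|U|=|\{W>0\}|=|\Omega|$, so $U$ is dense in $\Omega$.

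If $d$ is odd, we have to show that $c$ is constant. Let $I$ be the projection of
$\Omega$ to the $y$-axis, which is an open interval. The slices of $\rho$ and $W$
depend continuously on $y$ in $L^2(\R^{2n})$. Since $\rho\in H^1_0(\Omega)$ and
$W\in H^1_0(\Omega^*)$, these slices are given by the pointwise values inside the
respective domain and by zero outside. Hence $\|\rho(\cdot,y)\|=\|W(\cdot,y)\|>0$ for
every $y\in I$, and $U$ projects onto $I$. The formula $c=z-\frac2bJ\xi^z$ on $U$
now shows that $c$ has a smooth representative on $I$. We differentiate the first
identity in \eqref{EQ:SHIFT}. The mixed term is odd in $z-c(y)$, so
\[
 \|\del_y\rho\|^2=\|\del_yW\|^2+\|c'(y)\cdot\nabla_zW\|^2 .
\]
By \eqref{EQ:RIGID}, this forces $c'=0$.

In both cases, \eqref{EQ:SHIFT} gives $\Omega=\Omega^*+(c,0)$ up to a null set. It
also gives $\mathrm dA=-\mathrm d\xi=\mathrm dA_b$ in $U$, and hence in $\Omega$.
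\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:ODD}]
Let $\lambda_m$ be the infimum in \eqref{OP}.

\emph{Step 1: Existence.}
By Theorem~\ref{THM:FK}, there is a minimizing sequence of the form
$(A_b,\Omega_j^*)$. Its eigenfunctions $W_j$ are axial, and they are non-increasing
in $r$ because $\kappa\ge0$. Their Steiner symmetrizations $v_j$ are non-increasing
in both $r$ and $|y|$, and
\[
 \|v_j\|=1,\qquad|\{v_j>0\}|=m,\qquad\E(v_j)\le\E(W_j)\to\lambda_m .
\]
The potential term gives $\int_{\{r>L\}}v_j^2\le CL^{-2}$. For $|y|>L$, the slice
$\{v_j(\cdot,y)>0\}$ is a ball of measure at most $m/(2L)$. Poincar\'e's inequality
in $z$ thus gives $\int_{\{|y|>L\}}v_j^2\le CL^{-1/n}$. Therefore a subsequence
converges in $L^2$ and a.e. The function $v=\liminf v_j$, taken along this
subsequence, has the same monotonicity properties. It satisfies $\|v\|=1$,
$\E(v)\le\lambda_m$ and $|\{v>0\}|\le m$.

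Let $S=\{v>0,\ z\ne0,\ y\ne0\}$, and let $\Omega$ be the union of the cylinders
$\{|z'|<|z|,\ |y'|<|y|\}$ over all $(z,y)\in S$. This is a star-shaped domain
contained in $\{v>0\}$, and $s\overline S\subset\Omega$ for $0<s<1$. The function
$v(\cdot/s)$ is supported in $s\overline S$. After a cut-off at infinity, it is
admissible for $\Omega$. Letting $s\nearrow1$, we obtain
$\lambda(A_b,\Omega)\le\lambda_m$. Dilating $\Omega$ to volume $m$ can only enlarge
it, and so yields a solution.

\emph{Step 2: Symmetry.}
For any solution, equality holds in Theorem~\ref{THM:FK}. This gives the claim on
the field, and it allows us to assume $A=A_b$ and
$\Omega=\Omega^*=\{|z|<R(y)\}$. Let $W$ be the positive normalized eigenfunction. We
translate $\Omega$ so that $\{y=0\}$ bisects its volume, and use the reflection
argument of Lopes \cite{Lopes}.

The domains $\Omega_\pm=\{|z|<R(\pm|y|)\}$ have volume $m$, and
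$W_\pm(z,y)=W(z,\pm|y|)$ is admissible for $\Omega_\pm$. By optimality,
$\E(W_\pm)\ge\lambda_m\|W_\pm\|^2$. The sum of these two inequalities is an
equality. Hence $W_+$ is a principal eigenfunction of $\Omega_+$, and it is real
analytic there. It equals $W$ for $y>0$, and therefore on the connected set
$\Omega\cap\Omega_+$. So $\min\{W,W_+\}\in H^1_0(\Omega\cap\Omega_+)$ is an
eigenfunction of $\Omega\cap\Omega_+$ with eigenvalue $\lambda_m$. It thus minimizes
the Rayleigh quotient in $\Omega$ and must equal $W$. Consequently
$\Omega=\Omega_+$ up to a null set, and $W=W_+$ is even in $y$.

Finally, the Steiner symmetrization of $W$ is admissible for the Steiner symmetral
of $\Omega$, which is a domain of volume $m$. By optimality, equality holds in
Lemma~\ref{LEM:SDR}(c) on almost every line parallel to the $y$-axis. On these lines,
the superlevel sets of $W$ are intervals, and by evenness they are centered. Hence
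$\Omega=\{W>0\}$ agrees with its Steiner symmetral up to a null set, which is the
assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:POL}]
Let $u$ be a minimizer, and set
\[
 f=|u|^*\in H^1(\R^3),\qquad \psi=2\alpha\,f^2*|x|^{-1}.
\]
The function $\psi$ is bounded, tends to zero at infinity, and is axial and strictly
decreasing in $r$. In particular, $\psi=\psi^*$ is a phase-field. Since
$D(|v|^2-f^2)\ge0$, every normalized $v\in H^1_{A_b}$ satisfies
\[
 P(v)\le\E_{A_b}(v)-\int\psi|v|^2+\alpha D(f^2).
\]
We minimize over $v$. Then we use \eqref{EST:DUAL}, the identity
$\int\psi f^2=2\alpha D(f^2)$, and Lemma~\ref{LEM:SDR}(d) on each pair of slices. We
obtain
\begin{equation}\label{CHAIN}
 P(u)\le\lambda(A_b,\psi)+\alpha D(f^2)\le\E_{A_b}(u)-\alpha D(f^2)\le P(u).
\end{equation}
Thus $D(f^2)=D(|u|^2)$. For $y\ne y'$, the kernel $(|z|^2+|y-y'|^2)^{-1/2}$ is
strictly decreasing in $|z|$. By the equality case of Lemma~\ref{LEM:SDR}(d), almost
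all nonzero slices of $|u|$ are translates of those of $f$ by one common vector.
After a magnetic translation, we therefore have $|u|=f$. Equality in \eqref{CHAIN}
now says that $u$ is a ground state of the linear operator
$(-i\nabla-A_b)^2-\psi$.

Let $v$ be any ground state of this operator. Then \eqref{EST:DUAL} gives
$\int\psi(|v|^*)^2\le\int\psi|v|^2$. Applying Lemma~\ref{LEM:SDR}(b) on slices, we
conclude that $|v|=|v|^*$. The operator commutes with rotations about the $y$-axis.
Hence every nonzero angular Fourier component $u_\ell$ of $u$ is a ground state, so
$|u_\ell|$ is non-increasing in $r$. But $u_\ell\in H^2_{\rm loc}(\R^3)$ is
continuous, and it vanishes on the axis if $\ell\neq0$. Therefore $u_\ell=0$ for all
$\ell\ne0$, and $u$ is axial.

It follows that $u$ is a ground state of the real operator $H_0-\psi$. So $u$ is
positive up to a constant phase, and $P(u)=\E(u)-\alpha D(u^2)$. Steiner
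symmetrization keeps $u$ axial, preserves its norm, does not increase $\E$, and does
not decrease $D$. By minimality, it preserves $D$. The equality case of
Lemma~\ref{LEM:SDR}(d), now on pairs of lines parallel to the $y$-axis, shows that
$u$ is symmetric-decreasing in $y$ about a common plane. A translation in $y$
completes the proof.
\end{proof}

\end{document}
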